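# Topological Viehweg hyperbolicity and a sharp Arakelov inequality for stable pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the base of a topologically locally trivial family of KSBA stable pairs with maximal variation is of log general type. This settles a conjecture of Park. It follows from an inequality valid for every family of maximal variation: the canonical class of the base, plus an orbifold boundary measuring vanishing cycles, dominates an explicit and optimal multiple of the CM line bundle. The inequality contains Shentu's hyperbolicity theorem for stable minimal models, and extends it to Deligne–Mumford bases and to arbitrary variation.

## 1. Introduction

We work over $\mathbb C$. Let $\mathscr M$ be the reduced moduli stack of semi-log canonical (slc) stable pairs $(X,\Delta)$ of dimension $n\ge1$ and volume $v$, with a fixed denominator for the coefficients of $\Delta$. Let $M$ be its coarse space. The *variation* of a family is the dimension of its image in $M$.

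This setting covers Birkar's stable minimal models $(X,\Delta_0),\Delta_1$ with fixed invariants [Bi]. For a fixed small rational $a>0$, the pair $(X,\Delta_0+a\Delta_1)$ is stable. It determines $(\Delta_0,\Delta_1)$ up to finitely many choices, so the variation is unchanged.

For a stable family $f:(X,\Delta)\to S$ and sufficiently divisible $m$, let $\Lambda_m=f_*\mathcal O_X(m(K_{X/S}+\Delta))$, of rank $r_m$. We use the $\mathbb Q$-line bundles on $M$ given by
$$\lambda_m=\frac{2}{n\,m\,r_m}\det\Lambda_m,\qquad \lambda=\frac{2}{n(n+1)v}\,f_*\big((K_{X/S}+\Delta)^{n+1}\big).$$
Thus $\lambda$ is a multiple of the CM line bundle.

### 1.1. The best previous results

Viehweg's conjecture says that the base of a smooth family of canonically polarized varieties with maximal variation is of log general type. It was proved by Campana–Păun [CP], building on Viehweg–Zuo [VZ], and extended by Popa–Schnell [PS]. The strongest further results I know are the following.

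* **Singular fibres.** Shentu [Sh1, Theorem 1.1] proved it for *birationally admissible* families of stable minimal models, meaning those with a relatively simple normal crossing (snc) log birational model. Park [Pa, Theorem 1.3] proved it for Whitney equisingular families with Gorenstein rational singularities. He conjectured it for all Whitney equisingular stable families [Pa, Conjecture 1.5]. One moduli space of surfaces is treated in arXiv:2510.17678, §7.
* **Stacks.** Casalaina-Martin–Zhjeqi [CZ], extending Wei–Wu [WW1], treat Deligne–Mumford bases for log smooth families of klt pairs and for smooth families.
* **Arbitrary variation.** Campana's isotriviality conjecture and the Kebekus–Kovács conjecture are known for smooth families [Ta] and for log smooth klt families [WW2].
* **Effective bounds.** Let $(\bar S,D)$ be an snc compactification of the base, with $K_{\bar S}+D$ pseudo-effective. For birationally admissible families, Shentu [Sh2, Theorem 1.3] bounds $\lambda_m$ by $(\dim S)^{knmr_m-1}(K_{\bar S}+D)$ plus a multiple of $D$, for suitable $k\ge1$. He obtains the optimal bound when $\dim S=1$.

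### 1.2. New results

Call $f:(X,\Delta)\to S$ *topologically locally trivial* if every point of $X$ has a Euclidean neighbourhood in which $(X,\operatorname{Supp}\Delta)$ is homeomorphic, over an open set $O\subset S$, to a product $(J,J')\times O$. The homeomorphism need not respect a stratification, or even the singular locus.

In §3 we use vanishing cycles to define when a stable pair over $\mathbb C(S)$ has *acyclic reduction* along a prime divisor $T$ of a smooth variety $S$.

**Proposition 1.** *A stable family $f:(X,\Delta)\to S$ has acyclic reduction along $T=\{t=0\}$ if one of the following holds over a neighbourhood of the generic point of $T$.*

*(a) $f$ is topologically locally trivial.*

*(b) $f$ comes from a birationally admissible family of stable minimal models.*

*(c) $\Delta=0$, $n$ is even, and at each point where $f$ is not smooth the family is analytically $x_0^2+\dots+x_n^2=t^{2k}$ for some $k\geq 1$.*

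Let $B$ be a normal projective variety and $\mu:B\dashrightarrow M$ a rational map. Divisors are pulled back by rational maps on the domain of definition. For a prime divisor $Q\subset B$, consider all choices of

* a dominant morphism $g:S\to B$ from a smooth variety,
* a prime divisor $T\subset S$ dominating $Q$,
* a stable pair over $\mathbb C(S)$ with moduli map $\mu\circ g$ and acyclic reduction along $T$.

Let $e_Q$ be the least value of $\operatorname{ord}_T(g^*Q)$, or $\infty$ if there is no such choice. Put
$$C_\mu=\sum_Q\Big(1-\frac1{e_Q}\Big)Q .$$
The sum is finite. Indeed, $\mu$ is induced by a family over some variety étale over $B$, and that family is generically topologically locally trivial [Ve].

**Theorem A.** *Let $B$ be a normal $\mathbb Q$-factorial projective variety, and let $\mu:B\dashrightarrow M$ be generically finite onto its image. Then*
$$K_B+C_\mu-\mu^*\lambda\quad\text{is pseudo-effective.}$$
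*In particular $K_B+C_\mu$ is big. The same holds with $\lambda_m$ in place of $\lambda$. For no $n$ can $\lambda$ be replaced by $c\lambda$ with a constant $c=c(n)>1$.*

**Theorem B.** *Let $S$ be a smooth quasi-projective variety with snc compactification $(\bar S,D)$. Let $f$ be a stable family over $S$, with moduli map $\mu$ and variation $d$, having acyclic reduction along every prime divisor of $S$.*

1. *If $d>0$, then $\Omega^d_{\bar S}(\log D)$ contains a line bundle of Iitaka dimension $d$. Hence $S$ is of log general type if $d=\dim S$, and $f$ is isotrivial if $S$ is special in Campana's sense.*
2. *If $\bar\kappa(S)\ge0$, then $\bar\kappa(S)\ge d$.*
3. *If $K_{\bar S}+D$ is pseudo-effective, so are $K_{\bar S}+D-\mu^*\lambda$ and $K_{\bar S}+D-\mu^*\lambda_m$.*

Shentu's theorem is the case $d=\dim S$ of B(1) under hypothesis (b). Our hypothesis is strictly weaker (Example 7.2). Part (3) removes both the exponential factor and the error term from the bound in [Sh2].

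**Corollary C.**

1. *Park's conjecture holds.*
2. *Let $\mathcal S$ be a smooth proper integral Deligne–Mumford stack with projective coarse space, and let $\mathcal D$ be a reduced divisor. Suppose $\mathcal S\setminus\mathcal D$ carries a stable family of maximal variation with acyclic reduction along every prime divisor of an étale atlas. Then $K_{\mathcal S}+\mathcal D$ is big.*
3. *The moduli stacks of stable pairs and of stable minimal models have a canonical finite stratification such that Theorem B applies to every smooth quasi-projective variety mapping to a stratum.*
4. *A non-isotrivial family of canonically polarized varieties of even dimension over $\mathbb P^1$, with smooth general fibre and at worst ordinary double points on all fibres, has at least five singular fibres.*

The stratification in [Sh1] depends on a choice of resolutions, whereas the one in (3) involves no choices. We do not treat unpolarized fibres that are not of general type, which [PS], [Pa] and [Ta] allow.

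**Method and credit.** Fibre products and cyclic covers are used as in [VZ]. Controlling poles by characteristic varieties is an idea of [PS] and [Pa]. The determinant section and the passage to a weight-graded piece appear in [Sh2]. The use of the orbifold base follows Campana, Jabbusch–Kebekus and Taji. The new ingredients are a perverse sheaf generated by a root of a local pluricanonical generator (§3), a pole estimate depending only on that sheaf (§4), and a count of standard monomials giving the sharp constant (§5).

## 2. Results used

**(F1) Moduli** [Ko, KP, PX]. The stack $\mathscr M$ is proper and Deligne–Mumford, $M$ is projective, and $\lambda$ is ample. By the Knudsen–Mumford expansion, $\lambda_m\to\lambda$ numerically.

A *locally stable family* $f:(Y,\Gamma)\to S$ over a smooth base is flat and projective of pure relative dimension, with slc fibres and with $K_{Y/S}+\Gamma$ $\mathbb Q$-Cartier. We allow disconnected fibres. Such families are preserved by base change and fibre products, and $(Y,\Gamma+f^*T)$ is slc for every smooth divisor $T\subset S$.

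**(F2) Mixed Hodge modules** [Sa1, Sa2]. For a projective morphism $h:Z\to P$ of smooth varieties and a mixed Hodge module $\mathcal M$, viewed as a right $\mathscr D$-module,
$$\operatorname{gr}^F\mathcal H^0h_+\mathcal M=R^0h_*\big(\operatorname{gr}^F\mathcal M\otimes^L_{\operatorname{Sym}\mathcal T_Z}h^*\operatorname{Sym}\mathcal T_P\big).\tag{2.1}$$
Let $\mathcal N$ be a mixed Hodge module, viewed as a left module, and let $T=\{t=0\}$ be a smooth divisor. Index the $V$-filtration so that $t\partial_t-\alpha$ is nilpotent on $\operatorname{gr}_V^\alpha$. Then
$$\partial_t:\operatorname{gr}^F_p\operatorname{gr}_V^\alpha\mathcal N\xrightarrow{\ \sim\ }\operatorname{gr}^F_{p+1}\operatorname{gr}_V^{\alpha-1}\mathcal N\qquad(\alpha<0).\tag{2.2}$$
If $\mathcal N$ is smooth off $T$, then $V^0\mathcal N$ is Deligne's lattice with residue eigenvalues in $[0,1)$. In particular it is torsion-free.

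**(F3) Vanishing cycles** [Ma]. For a constructible complex $\mathcal P$ on a complex manifold and a holomorphic function $t$,
$$\operatorname{Supp}\phi_t\mathcal P=\{y: t(y)=0,\ dt_y\in SS(\mathcal P)\}.$$
If $\mathcal P$ is the de Rham complex of a holonomic module $\mathcal C$, then $SS(\mathcal P)=\operatorname{Ch}(\mathcal C)$.

**(F4) Negativity** [Zu, Br]. Consider a polarizable variation of Hodge structure with unipotent local monodromy, on the complement of an snc divisor in a projective manifold. If an invertible subsheaf of its canonically extended Higgs bundle is killed by the Higgs field, then its dual is pseudo-effective.

**(F5) Slopes.** A divisor is pseudo-effective if and only if it is nonnegative on all movable curve classes [BDPP]. For a movable class, Harder–Narasimhan (HN) filtrations exist, and reflexive tensor products of semistable sheaves are semistable [GKP].

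Let $(B,C)$ be a projective snc pair with rational coefficients in $[0,1]$. Call a finite Galois cover $\gamma:B'\to B$ *adapted* if $B'$ is smooth, $\gamma^*C$ is integral, and the union of the branch divisor and $C$ is snc, with snc preimage. If locally $C=\sum c_i\{t_i=0\}$, let $\mathcal T_C\subset\gamma^*\mathcal T_B$ be the bundle generated by the $t_i^{c_i}\partial_{t_i}$. Then $c_1(\mathcal T_C)=-\gamma^*(K_B+C)$.

If $K_B+C$ is pseudo-effective and $\alpha$ is movable, then all HN slopes of $\mathcal T_C$ with respect to $\gamma^*\alpha$ are $\le0$ [CP, Theorem 1.3]. The choice of cover is immaterial, since HN filtrations commute with finite pull-back.

## 3. Acyclic families

In §§3–4 we freely shrink $S$ around the generic point of $T$. So $S$ is affine, with étale coordinates $t=t_1,t_2,\dots$ and $T=\{t=0\}$. We identify relative and absolute top forms by wedging with $dt_1\wedge dt_2\wedge\cdots$.

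Let $f:(Y,\Gamma)\to S$ be locally stable. A *chart* consists of an affine open set $Y_0\subset Y$, a generator $\sigma_0$ of some $\mathcal O_{Y_0}(m(K_{Y/S}+\Gamma))$, and a closed embedding of $Y_0$ in a smooth affine $S$-scheme $P_0$.

Choose a smooth affine scheme $Z^\circ$, étale with dense image over $(Y_0)_{\rm reg}\setminus\Gamma$, on which $\sigma_0=\omega_0^m$ for a top form $\omega_0$. The map $h:Z^\circ\to P_0$ is affine and unramified. Hence $h_+\omega_{Z^\circ}$ is a single regular holonomic module, containing $h_*\omega_{Z^\circ}$. Define
$$\mathcal C=\omega_0\cdot\mathscr D_{P_0}\subset h_+\omega_{Z^\circ},\qquad \mathcal P=\operatorname{DR}(\mathcal C).$$

An operator kills $\omega_0$ exactly when it kills a local branch of $\sigma_0^{1/m}$ at a general point of each component of $Y_0$. This gives the following properties.

* The module $\mathcal C$ does not depend on $Z^\circ$ or on the root. If $Z^\circ$ misses some components of $Y_0$, the construction gives a quotient of $\mathcal C$.
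* The perverse sheaf $\mathcal P$ has no nonzero subobject with nowhere dense support in $Y_0$.
* On $(Y_0)_{\rm reg}\setminus\Gamma$, it is the shift of a rank one local system $\mathbb L$ of finite order.

Changing the embedding, or replacing $\sigma_0$ by a power, does not change $\mathcal P$. Multiplying $\sigma_0$ by a unit tensors $\mathcal P$ with a rank one local system on $Y_0$. So the next condition can be checked on any finite cover by charts.

**Definition 3.1.** The family $f$ is *acyclic along $T$* if, after shrinking $S$, we have $\phi_{t\circ f}\mathcal P=0$ on every chart.

**Definition 3.2.** A stable pair $(X,\Delta)$ over $\mathbf k=\mathbb C(S)$ has *acyclic reduction along $T$* if there are

* a locally stable family $(Y,\Gamma)$ over a neighbourhood of the generic point of $T$, acyclic along $T$, and
* a rational map $\rho:Y_{\mathbf k}\dashrightarrow X$ between schemes of the same dimension, with dense image and generically finite on each component,

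such that for all sufficiently divisible $m$
$$\rho^*H^0\big(X,m(K_X+\Delta)\big)\subset H^0\big(Y_{\mathbf k},m(K_{Y_{\mathbf k}}+\Gamma_{\mathbf k})\big).$$

**Lemma 3.3.** *The family $f$ is acyclic along $T$ if and only if, after shrinking $S$, on each chart $\operatorname{Ch}(\mathcal C)$ contains no nonzero covector pulled back from $S$. Fibre products of families acyclic along $T$ are acyclic along $T$.*

*Proof.* The covectors on $S$ having a pull-back in $\operatorname{Ch}(\mathcal C)$ form a conic constructible subset of $T^*S$. The canonical one-form vanishes on it, because it vanishes on the conic Lagrangian $\operatorname{Ch}(\mathcal C)$. So this subset lies in a finite union of conormal varieties. After shrinking, it lies in the union of the zero section and the conormal bundle of $T$. Now (F3) gives the first claim.

Take charts $Y_i\subset P_i$ of two acyclic families, with generators $\sigma_i=\omega_i^m$. The conormal vectors of $P_1\times_SP_2$ in $P_1\times P_2$ have the form $(\zeta,-\zeta)$ with $\zeta$ pulled back from $S$. So this submanifold is noncharacteristic for $\mathcal C_1\boxtimes\mathcal C_2$.

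The characteristic variety of the restriction consists of sums $\zeta_1+\zeta_2$ with $\zeta_i\in\operatorname{Ch}(\mathcal C_i)$. If such a sum is pulled back from $S$, then so is each $\zeta_i$, and hence both vanish.

Generically, the section $\omega_1\boxtimes\omega_2$ of the restriction is a root of $\sigma_1\boxtimes\sigma_2$. So any operator killing this section kills that root. The module of the product chart is therefore a subquotient of the restriction. ∎

**Lemma 3.4.** *Over an open set where $(Y,\Gamma)$ is klt, $\mathcal P$ is the intersection complex $IC(\mathbb L)$.*

*Proof.* We may assume the chart is klt. Extend $h$ to a projective morphism $\bar h:\bar Z\to P_0$ with $\bar Z$ smooth. By the klt condition, $\omega_0$ has order $>-1$ along every divisor, so it is regular on $\bar Z$.

Thus $\mathcal C$ lies in the image of $\mathcal H^0\bar h_+\omega_{\bar Z}\to h_+\omega_{Z^\circ}$. By the decomposition theorem it is semisimple. It has no summand with nowhere dense support, which proves the claim. ∎

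### Proof of Proposition 1

**(a)** We show that any topologically locally trivial locally stable family $(Y,\Gamma)\to S$ is acyclic. Work in a chart.

Let $j:U\hookrightarrow Y_0$ be the largest open subset of $Y_0\setminus\Gamma$ that is an integral homology manifold. It is Zariski open, since local homology is constructible. It contains $(Y_0)_{\rm reg}\setminus\Gamma$. It contains no double normal crossing point, so it is normal and log canonical.

The singular locus of $U$ has real codimension at least $4$. Poincaré duality on $U$ therefore gives $H^1(U,\mathbb Z/m)\cong H^1(U_{\rm reg},\mathbb Z/m)$. Hence the torsor of $m$-th roots of $\sigma_0$ extends to a finite étale cover $\tilde U\to U$. In particular $\mathbb L$ extends to a local system $\mathbb L_U$, and $K_{\tilde U}$ is Cartier.

Being log canonical, $\tilde U$ is Du Bois [KK]. Let $\pi$ be a resolution of $\tilde U$. The shifted constant sheaf of the homology manifold $\tilde U$ is its intersection complex. So $\mathbb Q^H_{\tilde U}\to R\pi_*\mathbb Q^H$ splits in the derived category of mixed Hodge modules.

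Applying $\operatorname{gr}^F_0\operatorname{DR}$ gives the map of zeroth Du Bois complexes [Sa3]. So $\mathcal O_{\tilde U}\to R\pi_*\mathcal O$ splits, and $\tilde U$ has rational singularities by Kovács's criterion [Kv]. As $K_{\tilde U}$ is Cartier, these singularities are canonical. Lemma 3.4 now gives $\mathcal P|_U=\mathbb L_U[\dim Y]$.

Since $\mathcal P$ has no subobject supported off $U$, it embeds in ${}^p\mathcal H^0(Rj_*\mathbb L_U[\dim Y])$. Take a trivializing neighbourhood $J\times O$, with $O$ a ball. The set $U$ is defined topologically, so there it equals $J_U\times O$ for some open $J_U\subset J$.

The local system $\mathbb L_U$ is then pulled back from $J_U$, and $Rj_*\mathbb L_U$ is pulled back from $J$. Since $t$ is a submersion on $O$, we get $\phi_t Rj_*\mathbb L_U=0$. The shifted vanishing cycle functor is perverse exact, so $\phi_t\mathcal P=0$.

**(b)** Here $\Delta=\Delta_0+a\Delta_1$ with $a\le1$. By the definition in [Sh1], there are a relatively snc pair $(X_2,\Delta_2)\to S$ and a common semi-log resolution $(X',\Delta')$ of $(X,\Delta_0+\Delta_1)$ and $(X_2,\Delta_2)$. The divisor $K_{X'}+\Delta'$ exceeds the pull-back of each log canonical divisor by an effective exceptional divisor.

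Let $Y$ be the normalization of $X_2$, and let $\Gamma$ be the reduced sum of the conductor and the preimage of $\Delta_2$. This family is log smooth, hence acyclic by (a).

A section of $m(K_X+\Delta)$ on the generic fibre pulls back to a section of $m(K_{X'}+\Delta')$. So it is regular along the prime divisors of $Y_{\mathbf k}$ outside $\Gamma$. Along $\Gamma$ it has poles of order at most $m$, because $(X,\Delta)$ is slc. This is the condition in Definition 3.2.

**(c)** The total space is Gorenstein and canonical, so locally $\mathcal P=IC_X$. This sheaf has no subobject or quotient supported on $t=0$. Hence $\phi_t\mathcal P$ is the image of (monodromy $-\,1$) on the perverse nearby cycles.

For the function $x_0^2+\dots+x_n^2$, the monodromy on the vanishing cycle is $(-1)^{n+1}=-1$. Its nearby cycles therefore split into the constant sheaf and a skyscraper, with monodromies $1$ and $-1$. Base change by $t\mapsto t^{2k}$ preserves the nearby cycles and raises the monodromy to the power $2k$. So $\phi_t\mathcal P=0$. ∎

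## 4. The local estimate

A *log form* over $\mathbf k=\mathbb C(S)$ is a pair $(Z,\omega)$, where $Z$ is a smooth affine $\mathbf k$-scheme of pure dimension $N$, and $\omega\ne0$ is an $N$-form with logarithmic poles at infinity.

Over a dense open subset of $S$, the degree $N$ cohomology of the fibres is a variation of mixed Hodge structure. By Deligne's theory, $F^N$ is the space of logarithmic $N$-forms. Let $w$ be least with $\omega\in W_w$, and put $\mathbb V=\operatorname{gr}^W_w$.

Let $(E=\bigoplus_{p=0}^NE^p,\theta)$ be the Higgs bundle of $\mathbb V$ at the generic point of $S$. Let $0\neq\bar\omega\in E^N$ be the class of $\omega$. For a prime divisor $T$, let $E_T\subset E$ be the $\mathcal O_{S,T}$-lattice obtained as $\operatorname{gr}_F$ of Deligne's lattice with residue eigenvalues in $[0,1)$. It is preserved by $\theta_\xi$ when $\xi$ is logarithmic along $T$.

**Remark 4.1.**

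1. Let $Z'\to Z$ be étale with dense image. Pull-back is injective on $F^N$, so its kernel has $F^N=0$. By strictness, $w$ is unchanged. By semisimplicity, $\bar\omega$ lies in a direct summand of $\mathbb V$ that maps isomorphically onto a direct summand of $\mathbb V'$. Thus a statement $\theta_{\xi_1}\cdots\theta_{\xi_k}\bar\omega\in E_T$ holds for $Z$ if and only if it holds for $Z'$.
2. By a *base change* $(S',T')\to(S,T)$ we mean a dominant morphism of smooth varieties with $T'$ dominating $T$. It multiplies residues by a positive integer, so $E_T$ maps into $E_{T'}$. If the monodromy along $T$ is unipotent, then $E_{T'}=E_T\otimes\mathcal O_{S',T'}$.

**Theorem 4.2.** *Let $f:(Y,\Gamma)\to S$ be locally stable, and let $\sigma\in H^0(Y,m(K_{Y/S}+\Gamma))$. Let $(Z,\omega)$ be a log form with $Z$ étale over $(Y_{\mathbf k})_{\rm reg}\setminus\Gamma$ and $\omega^m=\sigma$.*

1. *We have $\bar\omega\in E_T$.*
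2. *If $f$ is acyclic along $T$, then $\theta_{\xi_1}\cdots\theta_{\xi_k}\bar\omega\in E_T$ for all vector fields $\xi_1,\dots,\xi_k$ on $S$.*

In (2), the fields need not be tangent to $T$, and the zero divisor of $\sigma$ may degenerate arbitrarily along $T$.

*Proof.* Embed $Y$ in $P=\mathbb P^b\times S$, with projection $p:P\to S$. After replacing $\sigma$ by a power, cover $P$ by finitely many affine open sets $P_i$ such that $Y_i=Y\cap P_i$ is a chart with a generator $\sigma_i$ of degree $m$.

By Remark 4.1(1), we may assume that $Z$ is the generic fibre of a smooth affine scheme $Z^\circ$, étale over $Y_{\rm reg}\setminus(\Gamma\cup f^{-1}T)$. We may also assume that each $\sigma_i$ has an $m$-th root $\omega_i$ on the preimage of $Y_i$. Extend $Z^\circ\to P$ to a projective morphism $h:\bar Z\to P$, with $\bar Z$ smooth and $\Sigma=\bar Z\setminus Z^\circ$ an snc divisor.

Consider the mixed Hodge modules
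$$\mathcal M=h_+\omega_{\bar Z}(*\Sigma),\qquad\mathcal N=\mathcal H^0p_+\mathcal M .$$
The first is a single module because $Z^\circ\to P$ is affine and quasi-finite. Index the Hodge filtrations to start in degree $0$. Then $F_0\mathcal M=h_*\omega_{\bar Z}(\Sigma)$ and $F_0\mathcal N=p_*F_0\mathcal M$. After shrinking, $\mathcal N|_{S\setminus T}$ is the variation attached to $Z$.

*Proof of (1).* The pair $(Y,\Gamma+f^*T)$ is slc, so $t^{-1}\omega$ is a section of $\omega_{\bar Z}(\Sigma)$. Thus $t^{-1}\omega\in F_0\mathcal N$. Since $F_{-1}\mathcal N=0$, (2.2) gives $F_0\operatorname{gr}_V^\beta\mathcal N=0$ for $\beta<-1$. Hence $F_0\mathcal N\subset V^{-1}\mathcal N$, and $\omega\in V^0\mathcal N$.

Number the weight filtration of $\mathcal N$ as on the variation. The image of $\omega$ in $\mathcal N/W_w\mathcal N$ is torsion and lies in $V^0$, so it is zero. Therefore $\bar\omega$ is a section of $F_0\cap V^0$ of $\mathcal N'=\operatorname{gr}^W_w\mathcal N$. This proves (1).

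*Proof of (2).* Let $\mathcal G\subset\operatorname{gr}^F\mathcal M$ be the $\operatorname{Sym}\mathcal T_P$-submodule generated by $\omega$. We first bound its support in $T^*P$.

By the slc condition, $\omega_i\in F_0\mathcal M|_{P_i}$. On $h^{-1}(P_i)$ we have $\omega=u_i\omega_i$. The function $u_i$ is regular, because $u_i^m=\sigma/\sigma_i$ is regular and $\bar Z$ is normal.

By (2.1), $h_*\mathcal O_{\bar Z}$ acts on $\operatorname{gr}^F\mathcal M$, and this action commutes with $\operatorname{Sym}\mathcal T_P$. So multiplication by $u_i$ exhibits $\mathcal G|_{P_i}$ as a quotient of $\operatorname{Sym}\mathcal T_{P_i}\cdot\omega_i$.

The latter is a submodule of $\operatorname{gr}^F(\omega_i\mathscr D_{P_i})$, taken for the induced good filtration. Moreover $\omega_i\mathscr D_{P_i}$ is a quotient of the module $\mathcal C_i$ of the chart. Consequently
$$\operatorname{Supp}\mathcal G|_{P_i}\subset\operatorname{Ch}(\mathcal C_i).$$

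By Lemma 3.3, the coherent graded complex $\mathcal G\otimes^L_{\operatorname{Sym}\mathcal T_P}p^*\operatorname{Sym}\mathcal T_S$ is supported on the zero section. Hence it is exact in all sufficiently large graded degrees. By (2.1) there is a map of graded $\operatorname{Sym}\mathcal T_S$-modules
$$R^0p_*\big(\mathcal G\otimes^L_{\operatorname{Sym}\mathcal T_P}p^*\operatorname{Sym}\mathcal T_S\big)\longrightarrow\operatorname{gr}^F\mathcal N,$$
whose image in degree $0$ contains $\omega$. So $\operatorname{Sym}^l\mathcal T_S$ kills $\omega\in\operatorname{gr}^F\mathcal N$ for $l\gg0$. Since $\operatorname{gr}^FW_w\mathcal N\subset\operatorname{gr}^F\mathcal N$, it also kills $\bar\omega\in\operatorname{gr}^F\mathcal N'$.

Put $x=\xi_1\cdots\xi_k\bar\omega\in\operatorname{gr}_k^F\mathcal N'$. A power of the symbol of $\partial_t$ kills $x$. If $x$ were not in the image of $F_k\cap V^0$, it would have a nonzero class in $\operatorname{gr}_V^\alpha\operatorname{gr}^F_k\mathcal N'$ for some $\alpha<0$. By (2.2), no power of $\partial_t$ kills such a class. So $x$ comes from $F_k\cap V^0$, which proves (2). ∎

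## 5. The global inequality

**Lemma 5.1.** *Let $\mathcal T$ be a vector bundle on a projective manifold whose HN slopes for a movable class $\alpha$ are all $\le0$. Let $R$ be a torsion-free graded quotient algebra of $\operatorname{Sym}\mathcal T$ with $R_k=0$ for $k>N$. Then*
$$c_1(R)\cdot\alpha\ \ge\ \frac N2\,\operatorname{rk}(R)\;c_1(\mathcal T)\cdot\alpha .$$

*Proof.* Choose a basis $x_1,\dots,x_d$ of the generic fibre of $\mathcal T$ adapted to the HN filtration. Let $-b_i\le0$ be the slope of the factor to which $x_i$ belongs, so that $\sum b_i=-c_1(\mathcal T)\cdot\alpha$. Give $x^\beta$ the weight $\sum b_i\beta_i$.

Filter $\operatorname{Sym}^k\mathcal T$ by the saturated subsheaves spanned by the monomials of weight $\le s$. Outside codimension two, the graded piece of weight $s$ is a sum of tensor products of symmetric powers of HN factors. So it is semistable of slope $-s$. The corresponding piece of the image filtration on $R_k$ is a quotient of it, and hence has degree at least $-s$ times its rank.

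Order the monomials by degree, then by weight, then lexicographically. Call a monomial *standard* if its image in the generic fibre of $R$ is not a combination of images of smaller monomials. The standard monomials of degree $k$ and weight $s$ form a generic basis of the weight $s$ piece of $R_k$. Hence
$$-c_1(R)\cdot\alpha\le\sum_i b_i\sum_{x^\beta\text{ standard}}\beta_i .$$

The order is multiplicative, so every divisor of a standard monomial is standard. Fix $i$, and fix all exponents other than $\beta_i$. The values of $\beta_i$ giving standard monomials, if there are any, form an interval $\{0,\dots,l\}$ with $l\le N$. Their mean is at most $N/2$. So each inner sum is at most $\frac N2\operatorname{rk}R$. ∎

**Proposition 5.2.** *Let $(B,C)$ be a projective snc pair with rational coefficients in $[0,1]$, and let $\mu:B\to M$ be a morphism with $C\ge C_\mu$. If $K_B+C$ is pseudo-effective, then so is $K_B+C-\mu^*\lambda_m$.*

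*Proof.* **Step 1: a variation of Hodge structure.** Choose $j>0$ such that $(\det\Lambda_m)^{\otimes j}$ descends to a line bundle on $M$, and let $A$ be its pull-back to $B$. Put $r=jmr_m$ and $N=nr$, so that
$$A\sim_{\mathbb Q}\tfrac N2\,\mu^*\lambda_m .$$

Antisymmetrization embeds $(\det\Lambda_m)^{\otimes jm}$ in $\Lambda_m^{\otimes r}$. For a stable family $X$, the latter is the direct image of the $m$-th log pluricanonical sheaf of the fibre power $X^r$. So a nonzero rational section $a$ of $A$ defines, through $a^{\otimes m}$, a nonzero $m$-pluricanonical form $\sigma_a$ on $X^r$. This applies to every stable pair $X$ inducing $\mu$ over an extension of $\mathbb C(B)$. The construction commutes with isomorphisms and field extensions, and $\sigma_{ua}=u^m\sigma_a$.

Let $(Z,\omega)$ be the torsor of $m$-th roots of $\sigma_a$, with its tautological form. We take it over a dense affine open subset of the locus in $X^r$ that is smooth, off the boundary, and where $\sigma_a\neq0$. It is a log form because the fibre power is slc. Replacing $a$ by $ua$ multiplies $\omega$ by $u$.

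Choose such a pair $X_1$ over a finite extension $\mathbf k_1$ of $\mathbb C(B)$. We obtain $(\mathbb V,\bar\omega)$ as in §4.

We may replace $B$ by a log resolution, and $C$ by its strict transform plus the reduced exceptional divisor. The hypotheses persist, and the conclusion pushes forward. Thus we may assume that the branch locus of $\mathbf k_1$, the degeneracy locus of $\mathbb V$, and $C$ all lie in one snc divisor.

Kawamata's covering construction [Ka] and Abhyankar's lemma now give an adapted cover $\gamma:B'\to B$ with $\mathbf k_1\subset\mathbb C(B')$, on which $\mathbb V$ has unipotent local monodromy. Let $(\bar E,\theta)$ be its canonically extended Higgs bundle. Consider the rational map
$$\Phi:\gamma^*A\otimes\operatorname{Sym}\mathcal T_C\dashrightarrow\bar E,\qquad a\otimes\xi_1\cdots\xi_k\longmapsto\theta_{\xi_1}\cdots\theta_{\xi_k}\bar\omega .$$

**Step 2: $\Phi$ is regular.** It suffices to check this along each prime divisor $Q'\subset B'$. Let $Q=\gamma(Q')$, and let $c$ be its coefficient in $C$. Rescale $a$ so that it generates $A$ at $Q$.

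*Suppose $e_Q=\infty$.* Then $c=1$. Since $\mathscr M$ is proper, $X_1$ extends to a stable family after a base change of $(B',Q')$, and $\sigma_a$ extends over its fibre power. Theorem 4.2(1) and Remark 4.1(2) give $\bar\omega\in E_{Q'}$. Along $Q'$ the sections of $\mathcal T_C$ are the logarithmic vector fields, and these preserve $E_{Q'}$.

*Suppose $e=e_Q<\infty$.* Choose $g:S\to B$, $T$ and $X$ realizing $e$, and choose $(Y,\Gamma)$ and $\rho$ as in Definition 3.2. We claim that a power of $\rho^*\sigma_a$ extends to a log pluricanonical form on $Y^r/S$ near the generic point of $T$.

On the generic fibre this follows from Definition 3.2 and the Künneth formula. Since $Y^r$ is $S_2$, it remains to check regularity at the generic points of the fibre over $T$. There $Y^r\to S$ is smooth, so we may check after a base change $(S',T')\to(S,T)$ over which $X$ extends to a stable family $X'$.

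Let $t'$ be an equation of $T'$. The form $\sigma_a$ extends over $X'^r$. By (F1), $t'^{-m}\sigma_a$ has a pole of order at most $m$ along every divisor over $X'^r$. This remains true after a generically finite pull-back. Along the divisors in question $t'$ has order one, so $\rho^*\sigma_a$ has no pole there. This proves the claim.

By Lemma 3.3, $Y^r$ is acyclic along $T$. Theorem 4.2(2) and Remark 4.1(1) show that the log form attached to $X$ satisfies
$$\theta_{\xi_1}\cdots\theta_{\xi_k}\bar\omega\in E_T\qquad\text{for all }\xi_i\in\mathcal T_S.\tag{5.1}$$

Choose a common base change $(S'',T'')$ of $(S,T)$ and $(B',Q')$ over $B$, generically finite over $S$, on which $X$ and $X_1$ become isomorphic. This is possible because they have the same coarse moduli point, and the Galois group of $\gamma$ is transitive on the divisors above $Q$.

At a general point of $T$ there are analytic coordinates in which $g$ is given by $t_1=s_1^e$ and $t_i=s_i$ for $2\le i\le\dim B$. So $dg(\mathcal T_S)$ is spanned by
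$$t_1^{1-1/e}\partial_{t_1},\ \partial_{t_2},\ \dots,\ \partial_{t_{\dim B}} .$$
Since $c\ge1-1/e$, on $S''$ every section of $\mathcal T_C$ lifts to a section of the pull-back of $\mathcal T_S$ regular along $T''$. By (5.1), the values of $\Phi$ lie in $E_{T''}$. By unipotency and Remark 4.1(2), they lie in $E_{Q'}$.

**Step 3: degrees.** The operators $\theta_\xi$ commute. So the image of $\Phi$ is $G=\gamma^*A\otimes R$, where $R$ is a nonzero torsion-free graded quotient algebra of $\operatorname{Sym}\mathcal T_C$. It vanishes in degrees $>N$.

Generically $G$ is stable under the nilpotent operators $\theta_\xi$. Hence the Higgs field of $\bigwedge^{\operatorname{rk}R}\bar E$ kills $\det G$. By (F4), $-c_1(G)$ is pseudo-effective.

Let $\alpha$ be a movable class on $B$, and put $\alpha'=\gamma^*\alpha$. By (F5) and Lemma 5.1,
$$\operatorname{rk}(R)\,\gamma^*A\cdot\alpha'\ \le\ -c_1(R)\cdot\alpha'\ \le\ \frac N2\operatorname{rk}(R)\,\gamma^*(K_B+C)\cdot\alpha'.$$
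Thus $\mu^*\lambda_m\cdot\alpha\le(K_B+C)\cdot\alpha$ for every movable $\alpha$. ∎

### Proof of Theorem A

The number $e_Q$ depends only on the valuation defined by $Q$. So we may pass to a resolution on which $\mu$ is a morphism and $C_\mu$ has snc support, and push forward at the end.

We use the continuity argument of [CP]. Fix an ample divisor $H$, and let
$$\tau=\inf\{s\ge0:K_B+C_\mu+sH\text{ is pseudo-effective}\}.$$
For rational $s>\tau$, choose a general $H_s\sim_{\mathbb Q}sH$ with small coefficients, and apply Proposition 5.2 to $C=C_\mu+H_s$. Letting $s\to\tau$ shows that $K_B+C_\mu+\tau H-\mu^*\lambda_m$ is pseudo-effective. Letting $m\to\infty$ gives the same for $\lambda$.

Since $\mu^*\lambda$ is big, so is $K_B+C_\mu+\tau H$. Bigness is an open condition, so $\tau=0$. Optimality is shown in Example 7.1. ∎

## 6. Consequences

### Proof of Theorem B

We may assume $d>0$. Let $B$ be a smooth projective model of the algebraic closure of $\mathbb C(\mu(S))$ in $\mathbb C(S)$. Factor $\mu$ as $g:\bar S\dashrightarrow B$ followed by a morphism $\nu:B\to M$. By flattening, we may assume that every prime divisor of $\bar S$ dominates either $B$ or a divisor of $B$. This persists under further blow-ups of $B$.

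For a vertical prime divisor $T$, let $\ell_T$ be its multiplicity in the pull-back of $g(T)$. Write $D=D^h+D^v$ for the horizontal and vertical parts, and put
$$L=g^*K_B+\sum_{T\text{ vertical}}(\ell_T-1)T+D^v .$$
Pull-back of top forms gives $\mathcal O(L)\subset\Omega^d_{\bar S}(\log D)$, as one checks at the generic point of each divisor.

If $T\not\subset D$, then $e_{g(T)}\le\ell_T$ by hypothesis. So $\ell_T(1-1/e_{g(T)})\le\ell_T-1$, and therefore
$$L\ \ge\ g^*(K_B+C_\nu).\tag{6.1}$$

**(1)** By Theorem A and (6.1), $\kappa(L)\ge d$. Equality holds by the Bogomolov–Sommese inequality. By definition, a special variety admits no such line bundle.

**(3)** Let $\mathcal B\subset\Omega^1_{\bar S}(\log D)$ be the saturation of $g^*\Omega^1_B$, so that $\mathcal O(L)\subset\det\mathcal B$. By (F5), $K_{\bar S}+D-c_1(\mathcal B)$ is pseudo-effective. Combine this with (6.1) and Theorem A.

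**(2)** We follow Campana's proof of orbifold additivity [Ca]. Put $\Pi=K_{\bar S}+D-L$. After blowing up $B$, take a Kawamata cover $\gamma:B'\to B$ whose ramification index along each $g(T)$ is divisible by $\ell_T$. Let $\pi:S'\to\bar S$ be the normalization in $\mathbb C(S)\otimes_{\mathbb C(B)}\mathbb C(B')$, with induced map $g':S'\dashrightarrow B'$.

By Abhyankar's lemma, every vertical prime divisor of $S'$ has multiplicity one over a divisor of $B'$. The Hurwitz formula gives
$$\pi^*\Pi=K_{S'}-g'^*K_{B'}+\pi^*D^h .$$

Take a resolution $S''\to S'$ on which $g'$ becomes a morphism $g''$ and the preimage of $D$ is snc. Let $D''$ be the reduced horizontal part of that preimage. Since $\bar\kappa(S)\ge0$, the sheaf $g''_*\mathcal O(k(K_{S''/B'}+D''))$ is nonzero for some $k>0$. Such direct images are weakly positive for log canonical pairs [Ca, Fu].

Let $H$ be ample on $B$ and let $\epsilon>0$ be rational. By weak positivity, $K_{S''/B'}+D''+\epsilon g''^*\gamma^*H$ is $\mathbb Q$-linearly equivalent to a divisor whose negative part maps to codimension $\geq 2$ in $B'$. That part is exceptional over $S'$. Pushing forward to $\bar S$ shows that $\Pi+\epsilon g^*H$ is $\mathbb Q$-effective.

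For small $\epsilon$, the divisor $L-2\epsilon g^*H$ is also $\mathbb Q$-effective, by (6.1) and Theorem A. So $K_{\bar S}+D-\epsilon g^*H$ is $\mathbb Q$-effective, and $\bar\kappa(S)\ge d$. ∎

### Proof of Corollary C

**(1)** A Whitney equisingular projective family is topologically locally trivial, by Thom's first isotopy lemma. Apply Proposition 1(a) and Theorem B(1).

**(2)** The coarse space $B$ is normal and $\mathbb Q$-factorial. The divisor $K_{\mathcal S}+\mathcal D$ is the pull-back of $K_B+C$, where $C$ has coefficient $1$ on the image of $\mathcal D$ and $1-1/\ell_Q$ on any other prime divisor $Q$. Here $\ell_Q$ is the ramification index of an étale atlas over $Q$. By hypothesis $e_Q\le\ell_Q$ for these divisors. So $C\ge C_\mu$, and Theorem A applies.

**(3)** Let $\mathscr M_0$ be the reduced moduli stack. Let $\mathscr M_{i+1}$ be the reduced complement of the largest open substack of $\mathscr M_i$ over which the universal pair is topologically locally trivial, as tested on étale charts. That open substack is dense by Verdier's generic triviality theorem [Ve], so the process stops. Topological local triviality is preserved by base change, so Proposition 1(a) applies.

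**(4)** Near each node the family is $\sum x_i^2=t^k$. By Proposition 1(c), a ramified base change of degree two gives $e_Q\le2$ at each singular value. Elsewhere $e_Q=1$. If there are $s$ singular fibres, Theorem A gives $-2+s/2>0$. ∎

## 7. Two examples

**Example 7.1 (the constant is optimal).** Let $X\to B=\overline M_{0,4}$ be the universal curve, with disjoint sections $\Sigma_1,\dots,\Sigma_4$. Put $\Delta=a\sum\Sigma_i$, with $a\in(\frac12,1]$ rational. This is a stable family with $v=4a-2$ and three singular fibres. Hence $\deg(K_B+C_\mu)\le1$.

We have $K_{X/B}^2=-3$, $K_{X/B}\cdot\Sigma_i=1$ and $\Sigma_i^2=-1$. So
$$(K_{X/B}+\Delta)^2=(2a-1)(3-2a),\qquad\deg\mu^*\lambda=\frac{3-2a}{2}.$$
This degree tends to $1$ as $a\to\frac12$.

Passing to the $n$-th fibre power replaces $\Lambda_m$ by $\Lambda_m^{\otimes n}$. This leaves $\mu^*\lambda_m$, and hence $\mu^*\lambda$, unchanged. So the constant is optimal in every fibre dimension.

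**Example 7.2 (the hypothesis is strictly weaker).** Take a Lefschetz pencil of quintic surfaces containing a very general quintic. Pull it back to the double cover $S\to\mathbb P^1$ branched at its $256$ singular values. By Proposition 1(c), the resulting family $X\to S$ has acyclic reduction everywhere. It is not Whitney equisingular, since smooth fibres acquire nodes.

It is not birationally admissible either. Otherwise it would be birational to a smooth projective family over $S$. Each step of the relative minimal model program for such a family contracts disjoint $(-1)$-curves in the fibres, and so preserves smoothness. The output would be a projective small resolution of the relative canonical model $X$.

But $X$ is $\mathbb Q$-factorial, because its fibres are irreducible and its generic fibre has Picard number one. Since $X$ is singular, it has no projective small resolution.
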